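\documentclass[a4paper,oneside,12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{remark}[definition]{Remark}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Mod}{\operatorname{Mod}}

\title{Real points on intersections of branes and random 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $(A,B,A)$-branes of two real structures in random relative position meet transversely in exponentially many points of the $(B,A,A)$-brane of any real form. More generally, a random $3$-manifold group has exponentially many infinitesimally rigid representations with dense image in any given connected semisimple Lie group.
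\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}\label{sec:intro}

Let $\Sigma$ be a compact Riemann surface of genus $g>1$ and $G^c$ a connected complex semisimple Lie group. The moduli space $\mathcal{M}_{G^c}(\Sigma)$ of Higgs bundles is also a moduli space of flat connections, and Baraglia and Schaposnik \cite{BS16} showed that it carries natural involutions $i_1,i_2,i_3$ whose fixed point sets are branes. The involution $i_1$ comes from a real form of $G^c$, and $i_2$ from a real structure $f$ on $\Sigma$. The fixed point set $\mathcal{B}_f$ of $i_2$ contains the flat connections which extend over a $3$-manifold $M_f$ bounded by $\Sigma$. This paper is concerned with how these branes intersect. Two branes $\mathcal{B}_f,\mathcal{B}_{f'}$ have complementary dimensions, and flat connections on the closed manifold $M_f\cup M_{f'}$ give points of their intersection. The branes are non-compact and pass through singular points, so the dimension count does not guarantee a single irreducible intersection point, and still less one with holonomy in a prescribed real form. We show that typically there are exponentially many.\\

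To say what is typical we use the model of Dunfield and Thurston \cite{DT06}. Let $\nu$ be a finitely supported probability measure whose support generates the mapping class group $\Mod(\Sigma)$ as a semigroup, and let $w_n=\varphi_1\cdots\varphi_n$, where the $\varphi_t$ are independent with law $\nu$. By a {\em filling} of $\Sigma$ we mean a compact connected orientable $3$-manifold $M$ with $\partial M=\Sigma$ and $H^2(M,\R)=0$. Handlebodies and the manifolds $M_f$ are fillings. Given fillings $M,M'$, let $N_n=M\cup_{w_n}M'$. For two handlebodies this is a random Heegaard splitting. Our main result is the following:\\

\noindent\textbf{Theorem \ref{thm:main}} \textit{Let $G$ be a non-trivial connected semisimple Lie group. There is $c>0$ such that almost surely, for all large $n$, there are at least $e^{cn}$ homomorphisms $\psi:\pi_1(N_n)\to G$ with dense image and $H^1(\pi_1(N_n),\g_{\Ad\psi})=0$, no two of which differ by an automorphism of $G$.}\\

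The group $G$ may be compact, split or complex, of any rank, and its centre may be infinite. In Section \ref{sec:cons} we deduce that almost surely, for all large $n$:

\begin{itemize}
\item{The branes of $f$ and $w_nf'w_n^{-1}$ meet transversely in exponentially many fixed points of $i_1$, for any given real form (Theorem \ref{thm:branes}).}
\item{For any given Lie type, $\pi_1(N_n)$ surjects onto a product of exponentially many copies of the simple Chevalley group of that type over $\mathbb{F}_p$, for a set of primes $p$ of positive density (Theorem \ref{thm:finite}).}
\end{itemize}

The closest earlier work concerns finite groups. Dunfield and Thurston showed that the number of quotients of $\pi_1(N_n)$ isomorphic to a fixed finite simple group has a limiting distribution, which becomes Poisson as $g\to\infty$. Sawin and Wood \cite{SW22} found the limiting distribution of the profinite completion and asked about its linear representations. For Lie groups, geometry and gauge theory supply representations in rank one: a random Heegaard splitting is hyperbolic \cite{Mah10}, and every homology sphere other than $S^3$ has an irreducible representation in $SL(2,\CC)$ \cite{Zen18}. We know of no earlier existence result for random $3$-manifolds which allows an arbitrary $G$. Random balanced presentations behave in the opposite way. By work of Becker, Breuillard and Varj\'u under the generalised Riemann hypothesis, they have no Zariski dense representation in a fixed semisimple group (see \cite{BGl25}).\\

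The proof is dynamical. The trivial representation is fixed by all mapping classes, and it is a hyperbolic fixed point for the random walk. In Section \ref{sec:torelli} we find an element of the Torelli group which moves its unstable directions so as to cross its stable directions. This element occurs linearly many times in $w_n$, and each non-empty subset of these occurrences will give a representation. The main obstacle is that the trivial representation is a singular point of the moduli space. During a long passage near it, the relation of $\pi_1(\Sigma)$ splits into two equations of very different sizes, and we solve these in Section \ref{sec:passage}. The pieces are assembled in Section \ref{sec:random}.\\

The general scheme is that of a horseshoe near a homoclinic point, treated by the boundary value method of Shilnikov \cite{Shi67}. Hyperbolic dynamics on real character varieties of the punctured torus was studied by Cantat \cite{Can09}. The flows of Section \ref{sec:torelli} are limits of Goldman's twist flows \cite{Gol86}, and separating twists were studied near the trivial $SU(2)$-representation by Funar and March\'e \cite{FM13}. All the points we construct extend over the fillings. We do not treat the other fixed points of $i_2$, nor the duality conjectures of \cite{BS16}.

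%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Real structures and $3$-manifolds}\label{sec:real}

We recall the branes in terms of representations and introduce the coordinates used in the rest of the paper.

\subsection{The branes}

Non-abelian Hodge theory identifies $\mathcal{M}_{G^c}(\Sigma)$ with the space of conjugacy classes of reductive representations $\phi:\pi_1(\Sigma)\to G^c$. If $\sigma$ is an anti-holomorphic involution of $G^c$ and $f$ an orientation reversing involution of $\Sigma$, then by \cite[Section 6]{BS16}
\begin{equation*}
i_1(\phi)=\sigma\circ\phi,\qquad i_2(\phi)=\phi\circ f_*.
\end{equation*}
The complex structure of $\Sigma$ does not appear here, so the branes $\mathcal{B}_f$ of all such involutions lie in one space. Let $M_f$ be the quotient of $\Sigma\times[-1,1]$ by $(x,t)\mapsto(f(x),-t)$. It retracts onto $\Sigma/f$, which is non-orientable or has boundary, so $M_f$ is a filling. Representations which extend over $M_f$ lie in $\mathcal{B}_f$ \cite{BS14}.

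In forming $M\cup_wM'$ we glue $x\in\partial M'$ to $w(x)\in\partial M$. Thus a representation $\phi$ of $\pi_1(\Sigma)$ extends over this manifold when $\phi$ extends over $M$ and $\phi\circ w$ extends over $M'$.

\subsection{Coordinates at the trivial representation}\label{sec:coord}

Fix a non-trivial connected semisimple Lie group $G$ of dimension $d$, with Lie algebra $\g$, complexification $\g^c$ and Killing form $\langle\,,\,\rangle$. A holomorphic map is called {\em real} if it commutes with complex conjugation. Orbits always refer to simultaneous adjoint action, and a locally defined function is {\em invariant} if it is constant in the directions of the orbits.

Let $F$ be the fundamental group of $\Sigma$ with an open disc removed. It is free on $a_1,b_1,\dots,a_g,b_g$. The mapping class group $\Gamma$ of this bordered surface acts on $F$ fixing $\partial=\prod[a_i,b_i]$, and surjects onto $\Mod(\Sigma)$. We fix a lift to $\Gamma$ of each element of the support of $\nu$. Let $H=H^1(\Sigma,\R)$, with its intersection form $\omega$ and standard norm, and set
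\begin{equation*}
V=H\otimes\g^c=\Hom(H_1(\Sigma,\R),\g^c).
\end{equation*}
A point $p\in V$ defines a representation $\phi_p$ of $F$, sending $a_i,b_i$ to $\exp p(a_i),\exp p(b_i)$. We take its values in the simply connected group of $\g^c$, or in $G$ when $p$ is real. For $w\in\Gamma$ and small $p$, the Baker--Campbell--Hausdorff formula gives real equivariant holomorphic maps $F_w,\mu$ with
\begin{equation*}
\phi_{F_w(p)}=\phi_p\circ w,\qquad \exp\mu(p)=\phi_p(\partial),\qquad \mu\circ F_w=\mu.
\end{equation*}
The equation $\mu(p)=0$ says that $\phi_p$ is a representation of $\pi_1(\Sigma)$. We have
\begin{equation*}
F_w(p)=w^*p+R_w(p),\qquad \mu(p)=\mu_0(p)+\mu_1(p),\qquad \mu_0(p)=\sum_i[p(a_i),p(b_i)],
\end{equation*}
where $R_w=O(|p|^2)$ and $\mu_1=O(|p|^3)$. Both $R_w$ and $\mu_1$ vanish on $H\otimes\h$ for any abelian subalgebra $\h$. If $p=\sum v_i\otimes p_i$, then $\mu_0(p)=\frac12\sum\omega(v_i,v_j)[p_i,p_j]$. When the values of $p$ generate $\g^c$, the orbit of $p$ has dimension $d$ and $d\mu_0$ is surjective at $p$.

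\begin{proposition}\label{prop:filling}
Let $M$ be a filling. Near the trivial representation, the representations of $\pi_1(M)$ form a manifold, which restriction to $F$ embeds in $\mu^{-1}(0)$. Its image $L$ is a complex submanifold of $V$ defined by real equations, with tangent space $U\otimes\g^c$ at $0$, where $U\subset H$ is Lagrangian.
\end{proposition}
\begin{proof}
Replace $M$ by a homotopy equivalent $2$-complex with one vertex. The derivative of the relators at the trivial representation is the cellular coboundary tensored with $\g^c$. It is surjective since $H^2(M,\R)=0$, so the representations form a manifold with tangent space $H^1(M,\R)\otimes\g^c$. By Poincar\'e duality $H^1(M,\R)\to H$ is injective with Lagrangian image $U$.
\end{proof}

We write $L',U'$ for the corresponding objects of $M'$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The Torelli group near the trivial representation}\label{sec:torelli}

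Let $\mathcal{I}\subset\Gamma$ be the subgroup acting trivially on $H$. We shall see that after rescaling, elements of $\mathcal{I}$ approximate a large family of Hamiltonian flows on $V$.

\subsection{Limits of Dehn twists}

Write $x_i=p(a_i)$ and $z_i=p(b_i)$. The flow of a function $h$ on $V$ is given by $\dot z_i=\nabla_{x_i}h$, $\dot x_i=-\nabla_{z_i}h$, with gradients taken using the Killing form. If $h$ is invariant its flow preserves $\mu_0$. For $a,b\in H_1(\Sigma,\R)$ put
\begin{equation*}
h_{a,b}(p)=\langle[p(a),p(b)],[p(a),p(b)]\rangle.
\end{equation*}
The real span of the $Sp(2g,\Z)$-translates of $h_{a_1,b_1}$ is $Sp(2g,\R)$-invariant by Zariski density. It therefore contains $h_{a,b}$ whenever $a\cdot b\neq0$, and so by continuity for all $a,b$. Let $\mathfrak{L}$ be the real Lie algebra which this span generates under the Poisson bracket. It is $Sp(2g,\R)$-invariant. The span $\mathfrak{q}$ of the functions $\langle p(a),p(b)\rangle$ generates the action of $Sp(2g,\R)$, so $\mathfrak{q}\oplus\mathfrak{L}$ is also a Lie algebra.

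\begin{proposition}\label{prop:approx}
Let $h\in\mathfrak{L}$ and suppose that its time one flow $\Psi$ is defined on a closed ball $B\subset V$. Given $\theta>0$, for every sufficiently small $\epsilon>0$ there are $u\in\mathcal{I}$ and a real equivariant holomorphic map $\Psi'$ on $B$ with
\begin{equation*}
|\Psi'-\Psi|<\theta,\qquad \phi_{\epsilon p}\circ u=\phi_{\epsilon\Psi'(p)}.
\end{equation*}
\end{proposition}
\begin{proof}
The Dehn twist about the curve $c=[a_1,b_1]$ lies in $\mathcal{I}$. Its $k$-th power conjugates $a_1,b_1$ by $c^k$ and fixes the other generators. We have $\log\phi_{\epsilon p}(c)=\epsilon^2[x_1,z_1]+O(\epsilon^3)$. Take $k=\lfloor t/\epsilon^2\rfloor$ with $t\in\R$. As $\epsilon\to0$, the induced map of $p$ converges locally uniformly on $V$ to the map which applies $e^{t\ad[x_1,z_1]}$ to $x_1,z_1$ and fixes the other entries. This is the time $t$ flow of $-\frac12h_{a_1,b_1}$, which is complete.

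For fixed $w\in\Gamma$ the map $\epsilon^{-1}F_w(\epsilon p)$ converges to $w^*p$. By conjugation we thus obtain the flows of all $Sp(2g,\Z)$-translates of $h_{a_1,b_1}$, and hence all finite compositions of them. By the product and commutator formulas for flows, such compositions approximate the flow of any element of $\mathfrak{L}$, uniformly on compact sets where it is defined \cite[Section 4.8]{For17}.
\end{proof}

\subsection{Critical points}

Identify $\{z=0\}\subset V$ with the space $(\g^c)^g$ of tuples $x=(x_1,\dots,x_g)$. Let $Y\partial_l$ denote the vector field with $\dot x_l=Y$ and all other components zero. Let $\mathcal{P}$ be the smallest real space of polynomials which contains $\langle x_1,x_1\rangle$ and is stable under the vector fields
\begin{equation}\label{eq:fields}
x_j\partial_l,\qquad \ad_{x_i}^2(x_j)\partial_l,\qquad 1\le i,j,l\le g.
\end{equation}
Up to sign these fields are induced on $\{z=0\}$ by the functions $\langle x_j,z_l\rangle\in\mathfrak{q}$ and $\langle[x_i,x_j],[x_i,z_l]\rangle\in\mathfrak{L}$. Hence every element of $\mathcal{P}$ is the restriction of an element of $\mathfrak{q}\oplus\mathfrak{L}$. We call a critical point of an invariant function {\em non-degenerate} if the kernel of its Hessian is the tangent space to the orbit.

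\begin{proposition}\label{prop:crit}
Every real point $x$ of some non-empty Zariski open subset of $(\g^c)^g$ generates $\g$ and is a non-degenerate critical point of an element of $\mathcal{P}$.
\end{proposition}
\begin{proof}
We work with $\mathcal{P}^c=\mathcal{P}\otimes\CC$. After a complex conjugation of the tuple by $\Ad$, a generic $x_1$ lies in a fixed Cartan subalgebra $\h$, with roots $\Delta$. For $y\in\g^c$ write $y=y_0+\sum_{\alpha\in\Delta}y_\alpha$, and for $\beta,\gamma\in\Delta\cup\{0\}$ with $\beta+\gamma\in\Delta$ put
\begin{equation*}
c_\alpha=\langle y_\alpha,y_{-\alpha}\rangle,\qquad c_{\beta,\gamma}=\langle[y_\beta,y_\gamma],y_{-\beta-\gamma}\rangle.
\end{equation*}
We impose the following generic conditions:
\begin{itemize}
\item{Distinct linear forms $\beta-\gamma$, with $\beta,\gamma\in\Delta\cup\{0\}$, take distinct values at $x_1$.}
\item{For $y=x_l$, $l\ge2$, all $c_\alpha$ are non-zero, and $c_{\beta,\gamma}+c_{-\beta,-\gamma}\neq0$ when $\beta,\gamma,\beta+\gamma\in\Delta$.}
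\item{For $l\ge3$ and $\alpha\in\Delta$ we have $\langle x_{l,\alpha},x_{2,-\alpha}\rangle\neq\langle x_{2,\alpha},x_{l,-\alpha}\rangle$.}
\end{itemize}
The subalgebra generated by $x_1,x_2$ then contains each root space, so it is $\g^c$.\\

We first show that a vector $\dot x$ annihilated by the differentials of all elements of $\mathcal{P}^c$ is tangent to the orbit. Subtracting a tangent vector to the orbit, we may assume $\dot x_1\in\h$. Let $y=x_l$ with $l\ge2$, and consider the fields $D=\ad_{x_1}^2(y)\partial_l$ and $E=\ad_y^2(x_1)\partial_l$. For a polynomial $\chi$ with $\chi(0)=0$ we have, when $x_1\in\h$,
\begin{equation}\label{eq:spectral}
\chi(D)\langle y,y\rangle=\sum_{\alpha\in\Delta}\chi\big(2\alpha(x_1)^2\big)c_\alpha.
\end{equation}
The numbers $2\alpha(x_1)^2$, for $\alpha>0$, are distinct and non-zero, so the jets of $\chi$ at these numbers can be prescribed freely. It follows that $\dot x_1=0$ and $\dot c_\alpha=0$.

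Now restrict $\mathcal{P}^c$ to the set where $x_1$ has its given value. The restricted space is stable under $D$ and $E$. As $D$ is diagonalisable, this space contains the $D$-eigencomponents of its elements. In particular it contains $c_\alpha$ and
\begin{equation*}
Ec_\alpha=\sum(\beta-\gamma)(x_1)\,(c_{\beta,\gamma}-c_{-\beta,-\gamma}),
\end{equation*}
the sum being over unordered pairs $\{\beta,\gamma\}\subset\Delta\cup\{0\}$ with $\beta+\gamma=\alpha$. The terms have non-zero coefficients and distinct $D$-eigenvalues $\frac32\alpha(x_1)^2+\frac12(\beta-\gamma)(x_1)^2$. Hence each $c_{\beta,\gamma}-c_{-\beta,-\gamma}$ has zero derivative along $\dot x$.

For $\gamma=0$ this function is $-2\alpha(y_0)c_\alpha$, so $\dot y_0=0$. Write $\dot y_\alpha=r_\alpha y_\alpha$. Then $\dot c_\alpha=0$ gives $r_{-\alpha}=-r_\alpha$, and the remaining pairs give
\begin{equation*}
(r_\beta+r_\gamma-r_{\beta+\gamma})(c_{\beta,\gamma}+c_{-\beta,-\gamma})=0.
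\end{equation*}
Thus $r$ is additive, which means that $\dot x_l=[\zeta_l,x_l]$ for some $\zeta_l\in\h$. For $l\ge3$, applying $x_l\partial_2$ to $c_\alpha(x_2)$ gives the function $\langle x_{l,\alpha},x_{2,-\alpha}\rangle+\langle x_{2,\alpha},x_{l,-\alpha}\rangle$. Its derivative vanishes, so the third generic condition gives $\alpha(\zeta_l-\zeta_2)=0$. All the $\zeta_l$ agree, and $\dot x$ is tangent to the orbit.\\

Next we construct the Hessian. Near $x$, regard the simple eigenvalues $\alpha(x_1)$ of $\ad_{x_1}$ as invariant holomorphic functions $\hat\alpha$. By \eqref{eq:spectral}, at any nearby point there is $h\in\mathcal{P}^c$ whose $2$-jet is $(d\hat\alpha)^2$. Let $\Theta$ be a composition of flows of the fields \eqref{eq:fields} for small times. For $h\in\mathcal{P}^c$, the Taylor coefficients of $h\circ\Theta$ in these times lie in $\mathcal{P}^c$. Since $2$-jets form a finite dimensional space, the $2$-jet of $h\circ\Theta$ at $x$ is that of an element of $\mathcal{P}^c$. Therefore $(d(\hat\alpha\circ\Theta))^2$ is the $2$-jet at $x$ of an element of $\mathcal{P}^c$.

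As $\langle x_1,x_1\rangle=\sum\hat\alpha^2$, the span of all the covectors $d(\hat\alpha\circ\Theta)$ contains $d(\langle x_1,x_1\rangle\circ\Theta)$. Taking Taylor coefficients, it contains the differentials of all elements of $\mathcal{P}^c$. By the first part it is the conormal space of the orbit. Choose a basis from among these covectors and add their squares. This gives an element of $\mathcal{P}^c$ with a non-degenerate critical point at $x$. If $x$ is real, the space $\{h\in\mathcal{P}^c:dh(x)=0\}$ is the complexification of its real part. Non-degeneracy is a Zariski open condition on it, so it holds for some real $h$.
\end{proof}

\subsection{A transverse intersection}

A basis $v_i$, $i=\pm1,\dots,\pm g$, of $H$ is {\em adapted} if $\omega(v_i,v_j)=0$ unless $i+j=0$. Given such a basis and $x,y\in(\g^c)^g$, we write
\begin{equation*}
x^+=\sum_{i>0}v_i\otimes x_i,\qquad y^-=\sum_{i>0}v_{-i}\otimes y_i.
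\end{equation*}
These vectors form subspaces $V^+,V^-$ of $V$, both contained in $\mu_0^{-1}(0)$. For regular semisimple $X\in\g^c$ let $P_X$ be the orthogonal projection onto its centraliser, and set
\begin{equation*}
m(x,y)=[x_1,y_1]+P_{x_1}[x_2,y_2].
\end{equation*}
The two terms lie in complementary subspaces, so $m=0$ if and only if both vanish.

\begin{definition}
A pair $(x,y)$ is matched if $x_1$ is regular semisimple, $m(x,y)=0$, and the linear map $\zeta\mapsto m(x,[\zeta,y])$ of $\g^c$ is invertible.
\end{definition}

The reason for this definition will appear in Proposition \ref{prop:relation}.

\begin{proposition}\label{prop:model}
For any adapted basis there are a real matched pair $(x_*,y_*)$ and a map $\Psi$, the time one flow of an element of $\mathfrak{L}$ followed by $\Ad_k$ for some $k\in G$, such that:
\begin{itemize}
\item{Each of $x_*,y_*$ generates $\g$, and $\langle x_{*1},x_{*1}\rangle\neq0$.}
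\item{$\Psi$ is defined near $x_*^+$, and $\Psi(x_*^+)=y_*^-$.}
\item{The tangent spaces of $V^+$ and $\Psi^{-1}(V^-)$ at $x_*^+$ meet only in the tangent space to the orbit.}
\end{itemize}
\end{proposition}
\begin{proof}
Any two adapted bases differ by an element of $Sp(2g,\R)$ and a rescaling of the vectors. Neither affects the statement, so it suffices to find one basis for which it holds.

The pair $(x,x)$ is matched for generic $x$. Indeed $m(x,x)=0$. If $\h$ is the centraliser of $x_1$, then $\zeta\mapsto[x_1,[\zeta,x_1]]$ vanishes on $\h$ and is invertible on $\h^\perp$. On $\h$ the second term is given by the quadratic form $-\sum_\alpha\alpha(\zeta)^2c_\alpha(x_2)$. This is non-degenerate when all $c_\alpha=1$, and hence generically.

Take a generic real $x$ with $\langle x_1,x_1\rangle\neq0$. By Proposition \ref{prop:crit} it is a non-degenerate critical point of $Q+h|_{z=0}$, where $Q=\frac12\sum q_{ij}\langle x_i,x_j\rangle$ and $h\in\mathfrak{L}$. Perturbing $Q$, and moving $x$ slightly, we may assume that all principal minors of $(q_{ij})$ are non-zero. A substitution $x_i\mapsto x_i+\sum_{j<i}e_{ij}x_j$ then makes $Q$ diagonal. It is induced by an element of $Sp(2g,\R)$ and changes neither $x_1$ nor the $c_\alpha(x_2)$. So we may assume $Q=\frac12\sum q_i\langle x_i,x_i\rangle$ with all $q_i\neq0$.

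For small $t>0$, the time $t$ flow $\Psi_t$ of $h$ takes a neighbourhood of $x$ in $\{z=0\}$ to a Lagrangian graph $z=t\nabla h_t$, where $h_t\to h|_{z=0}$ as $t\to0$. The function $h_t$ is invariant because the graph lies in $\mu_0^{-1}(0)$. Thus $Q+h_t$ has a real non-degenerate critical point $y(t)$ tending to $x$. Let $a_i^*,b_i^*$ be the basis of $H$ dual to the generators and take
\begin{equation*}
v_i=a_i^*,\qquad v_{-i}=a_i^*-tq_ib_i^*.
\end{equation*}
This basis is adapted, with $V^+=\{z=0\}$ and $V^-=\{z=-t\nabla Q\}$. Hence $y(t)^-=\Psi_t(x(t)^+)$ for some real $x(t)$ tending to $x$, and non-degeneracy is the required condition on tangent spaces. Since $(x,x)$ is matched, the implicit function theorem gives $k\in G$ near the identity such that $(x(t),\Ad_ky(t))$ is matched. Take this pair and $\Psi=\Ad_k\circ\Psi_t$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

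\section{Long passages near the trivial representation}\label{sec:passage}

In this section we describe the representations which stay close to the trivial one along a long stretch of the random word.

\subsection{Regular segments}

The support of $\nu$ generates $Sp(2g,\Z)$ as a semigroup when acting on $H$. This group is Zariski dense in $Sp(2g,\R)$, so the Lyapunov exponents of the matrices $A_t=\varphi_t^*$ are simple \cite{GM89}, \cite[Chapter 10]{BQ16}. We number them so that
\begin{equation*}
0<\lambda_1<\dots<\lambda_g,\qquad \lambda_{-i}=-\lambda_i.
\end{equation*}
Let $\lambda$ be the least of the numbers $\lambda_1,\lambda_2-\lambda_1,\dots,\lambda_g-\lambda_{g-1}$, and put $\delta=\lambda/100$.

A {\em segment} is a word $\varphi_1\cdots\varphi_T$ in the support of $\nu$, together with adapted bases of unit vectors $v_i(t)$, $0\le t\le T$, such that $A_tv_i(t-1)\in\R v_i(t)$. Transport by the $A_t$ or their inverses then takes $v_i(s)$ to a multiple $\ell_i(s,t)v_i(t)$. A segment is of one of three kinds, {\em initial}, {\em middle} or {\em final}, and we put respectively
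\begin{equation*}
\rho(t)=T-t,\qquad \rho(t)=\min(t,T-t),\qquad \rho(t)=t.
\end{equation*}
The ends at which $\rho=0$ are called {\em inner ends}. Let $H^\pm(t)$ be the span of the $v_i(t)$ with $\pm i>0$.

\begin{definition}\label{def:regular}
A segment is $K$-regular if for all $i,s,t$
\begin{equation*}
\begin{aligned}
|\omega(v_i(s),v_{-i}(s))|&\ge K^{-1}e^{-\delta\rho(s)},\\
\big|\log|\ell_i(s,t)|-\lambda_i(t-s)\big|&\le\log K+\delta|t-s|+2\delta\rho(s).
\end{aligned}
\end{equation*}
For an initial segment we also require the projection $H^-(0)\to H/U$ to have an inverse of norm at most $e^{\delta T}$. For a final segment we require the same of $H^+(T)\to H/U'$.
\end{definition}

Fix $K$. Constants $C$ and implied constants may depend on $K$, but not on the segment or on the small parameter $\epsilon$ below. We write $o(1)$ for a quantity which tends to zero as $\epsilon\to0$ and $T\to\infty$, uniformly in the segment and in the boundary data.

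Consider a sequence $p(t)=\sum v_i(t)\otimes p_i(t)$ in $V$ with $p(t)=A_tp(t-1)+r(t)$. For any $t,t'$ we have
\begin{equation*}
p_i(t)=\ell_i(t',t)p_i(t')\pm\sum_{\min(t,t')<s\le\max(t,t')}\ell_i(s,t)r_i(s).
\end{equation*}
Suppose that $|r(s)|\le Re^{-\beta\rho(s)}$. Taking a coordinate at time $s$ costs a factor $Ce^{\delta\rho(s)}$, so the $s$-th term is at most
\begin{equation*}
CR\exp\big(\lambda_i(t-s)+\delta|t-s|-(\beta-3\delta)\rho(s)\big).
\end{equation*}
Put $T_i=T$ for $i>0$ and $T_i=0$ for $i<0$. Using $\rho(s)\ge\rho(t)-|t-s|$ and summing a geometric series, we get
\begin{equation}\label{eq:a}
|p_i(t)-\ell_i(T_i,t)p_i(T_i)|\le CRe^{-\kappa\rho(t)}\quad\text{if }0\le\kappa\le\min(|\lambda_i|-2\delta,\beta-3\delta).
\end{equation}
For a middle segment let $t_0=\lfloor T/2\rfloor$. In a sum between $t_0$ and $t$ we have $|t-s|=\rho(s)-\rho(t)$. Taking first $t=T_i$ and then a general $t$, we obtain
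\begin{align}
p_i(t_0)=\ell_i(T_i,t_0)\big(p_i(T_i)+O(R)\big)&\quad\text{if }\beta\ge|\lambda_i|+5\delta,\label{eq:b}\\
|p_i(t)-\ell_i(t_0,t)p_i(t_0)|\le CRe^{-\kappa\rho(t)}&\quad\text{if }|\lambda_i|+2\delta\le\kappa\le\beta-3\delta.\label{eq:c}
\end{align}

\subsection{The boundary value problem}

We look for sequences with $p(t)=F_{\varphi_t}(p(t-1))$, so that $r(t)=R_{\varphi_t}(p(t-1))$. The data $x,y$ range over a fixed bounded open subset of $(\g^c)^g$. At inner ends we prescribe, for $i>0$,
\begin{equation*}
p_{-i}(0)=\epsilon y_i,\qquad p_i(T)=\epsilon x_i.
\end{equation*}
On an initial segment the first condition is replaced by $p(0)\in L$, and on a final segment the second is replaced by $p(T)\in L'$. Put $\kappa_1=\lambda_1-2\delta$ and $\kappa_2=\lambda_2-2\delta$.

\begin{proposition}\label{prop:bvp}
For small $\epsilon$ and large $T$ this problem has a unique solution with $|p(t)|\le C\epsilon e^{-\kappa\rho(t)}$, where $\kappa=\kappa_1$ for a middle segment and $\kappa=\lambda_1/2$ otherwise. The solution is a real equivariant holomorphic function of the data, and every solution of the linearised problem is obtained by differentiating it. At inner ends,
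\begin{equation*}
\epsilon^{-1}p(0)=\sum_{i>0}v_{-i}(0)\otimes y_i+o(1),\qquad \epsilon^{-1}p(T)=\sum_{i>0}v_i(T)\otimes x_i+o(1).
\end{equation*}
\end{proposition}
\begin{proof}
Let $\|p\|=\max_te^{\kappa\rho(t)}|p(t)|$. Given $p$, let $p'$ solve the linear recursion with $r(t)=R_{\varphi_t}(p(t-1))$ and the boundary conditions. We may take $R=C\|p\|^2$ and $\beta=2\kappa$. For a middle segment, \eqref{eq:a} gives $\|p'\|\le C(\epsilon+\|p\|^2)$.

For an initial segment write $L$ as $\{\pi(p)=S(p)\}$, where $\pi$ is the projection to $(H/U)\otimes\g^c$ and $S=O(|p|^2)$. We impose $\pi(p'(0))=S(p(0))$. Put $R'=\epsilon+\|p\|^2$. For $i>0$, \eqref{eq:a} gives $|p'_i(t)|\le CR'e^{-(\lambda_1-3\delta)\rho(t)}$. The last condition of Definition \ref{def:regular} then bounds the $H^-(0)$-part of $p'(0)$ by $CR'e^{-(\lambda_1-4\delta)T}$. Hence for $i<0$ we have $|\ell_i(0,t)p'_i(0)|\le CR'e^{-(\lambda_1-7\delta)T}$, and \eqref{eq:a} gives $\|p'\|\le CR'$ again. Final segments are symmetric.

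The same estimates applied to differences show that $p\mapsto p'$ is a contraction of a ball $\|p\|\le C\epsilon$, with Lipschitz constant $O(\epsilon)$. This proves existence, uniqueness, holomorphic dependence and the statement on the linearised problem. Reality and equivariance follow from uniqueness. By the bounds above, the coordinates which are not prescribed at an inner end are $O(\epsilon^2+\epsilon e^{-\lambda_1T/2})$ there.
\end{proof}

\subsection{The surface relation}

Along a solution $\mu(p(t))$ is constant. It vanishes on initial and final segments by Proposition \ref{prop:filling}. On a middle segment it is a function $\mu(x,y)$ of the data, and we must find its zero set $Z'$.

Let $(x_*,y_*)$ be a real matched pair and $P_*=P_{x_{*1}}$. The functions
\begin{equation*}
m'=(1-P_*)[x_1,y_1],\qquad m''=P_*P_{x_1}[x_2,y_2]
\end{equation*}
are part of a real holomorphic coordinate system near $(x_*,y_*)$. In it the manifold $Z=\{m=0\}$ is given by $m'=m''=0$.

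\begin{proposition}\label{prop:relation}
There is a polydisc about $(x_*,y_*)$ in these coordinates, independent of $K$, in which for small $\epsilon$ and large $T$ the set $Z'$ is the graph $(m',m'')=o(1)$ of a real holomorphic function on $Z$.
\end{proposition}
\begin{proof}
We evaluate $\mu$ at time $t_0$, and coordinates without an argument are taken at that time. Put $\tau=e^{-t_0}$, $\ell_i=\ell_i(T_i,t_0)$ and $\omega_i=\omega(v_i(t_0),v_{-i}(t_0))$. Then
\begin{equation}\label{eq:mu}
\mu=\sum_{i>0}\omega_i[p_i,p_{-i}]+\mu_1(p(t_0)).
\end{equation}
By regularity $C^{-1}\tau^{|\lambda_i|+\delta}\le|\ell_i|\le C\tau^{|\lambda_i|-\delta}$ and $C^{-1}\tau^\delta\le|\omega_i|\le1$. So for $i>0$ the numbers $\Lambda_i=\epsilon^2\omega_i\ell_i\ell_{-i}$ satisfy
\begin{equation*}
|\Lambda_i|\ge C^{-1}\epsilon^2\tau^{2\lambda_i+3\delta}.
\end{equation*}
Apply \eqref{eq:b} and \eqref{eq:a} with $R=C\epsilon^2$ and $\beta=2\kappa_1$. We find
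\begin{equation}\label{eq:first}
\begin{gathered}
p_1=\epsilon\ell_1(x_1+O(\epsilon)),\qquad p_{-1}=\epsilon\ell_{-1}(y_1+O(\epsilon)),\\
|p_i|\le C\epsilon\tau^{\lambda_1+\lambda-7\delta}\quad(|i|\ge2).
\end{gathered}
\end{equation}
Since $|\mu_1(p(t_0))|\le C\epsilon^3\tau^{3\kappa_1}$, it follows that
\begin{equation}\label{eq:lead}
\mu/\Lambda_1=[x_1,y_1]+o(1).
\end{equation}

This says nothing useful in the directions of the centraliser of $x_1$. To treat these, let $\h$ be the centraliser of $p_1$ and $P$ the orthogonal projection onto it. By \eqref{eq:first}, $\h$ is a Cartan subalgebra and $P=P_{x_1}+O(\epsilon)$ depends holomorphically on the data. We claim that
\begin{equation}\label{eq:second}
P\mu/\Lambda_2=P_{x_1}[x_2,y_2]+o(1)\quad\text{wherever}\quad(1-P)\mu=0.
\end{equation}

For small $p\in V$ put $q=(1-P)p$. Since $R_{\varphi_t}$ and $\mu_1$ vanish on $H\otimes\h$, we have
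\begin{equation}\label{eq:abelian}
|R_{\varphi_t}(p)|\le C|p||q|,\qquad|\mu_1(p)|\le C|p|^2|q|,\qquad|P\mu_1(p)|\le C|p||q|^2.
\end{equation}
For the last bound note that $P\mu_1$ is invariant under $\exp(\ad\h)$. Its term linear in $q$ is thus an invariant linear map on $H\otimes\h^\perp$, and so is zero.

Suppose that $(1-P)\mu=0$ and let $q(t)=(1-P)p(t)$. At time $t_0$ we have $q_1=0$, and
\begin{equation*}
|\omega_1[p_1,p_{-1}]|=|\omega_1[p_1,q_{-1}]|\ge C^{-1}\epsilon\tau^{\lambda_1+2\delta}|q_{-1}|.
\end{equation*}
This term of \eqref{eq:mu} lies in $\h^\perp$. Since $\h$ is abelian, \eqref{eq:first} and \eqref{eq:abelian} bound the other terms by $C\epsilon\tau^{\lambda_1+\lambda-8\delta}|q(t_0)|$. Therefore
\begin{equation}\label{eq:slow}
q_1=0,\qquad|q_{-1}|\le C\tau^{\lambda-10\delta}|q(t_0)|.
\end{equation}

Thus the two slowest modes are almost absent from $q$, and we deduce that $q$ decays at the next rate. Let $B=\max_te^{\kappa_2\rho(t)}|q(t)|$. By \eqref{eq:abelian}, the sequence $q(t)$ satisfies the linear recursion with $R=C\epsilon B$ and $\beta=\kappa_1+\kappa_2$. For $|i|\ge2$, \eqref{eq:a} gives
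\begin{equation*}
|q_i(t)|\le C(\epsilon+\epsilon B)e^{-\kappa_2\rho(t)}.
\end{equation*}
For $|i|=1$ we have $|\ell_i(t_0,t)|\le C\tau^{-2\delta}e^{\kappa_2(t_0-\rho(t))}$, so \eqref{eq:c} and \eqref{eq:slow} give
\begin{equation*}
|q_i(t)|\le C(\tau^{\lambda-12\delta}+\epsilon)Be^{-\kappa_2\rho(t)}.
\end{equation*}
Hence $B\le C\epsilon+o(1)B$, and so $B\le C\epsilon$. We can now apply \eqref{eq:b} and \eqref{eq:a} to $q$ with $R=C\epsilon^2$, obtaining
\begin{equation*}
\begin{gathered}
q_2=\epsilon\ell_2((1-P)x_2+O(\epsilon)),\qquad q_{-2}=\epsilon\ell_{-2}((1-P)y_2+O(\epsilon)),\\
|q_i|\le C\epsilon\tau^{\lambda_2+\lambda-7\delta}\quad(|i|\ge3).
\end{gathered}
\end{equation*}
As $[\h,\g^c]\subset\h^\perp$, we have $P[p_i,p_{-i}]=P[q_i,q_{-i}]$, which vanishes for $i=1$. Also $|P\mu_1(p(t_0))|\le C\epsilon^3\tau^{\kappa_1+2\kappa_2}$. Substituting in \eqref{eq:mu} proves \eqref{eq:second}.\\

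The projections $P$ and $P_*$ are close, so $1-P_*$ is injective on $\h^\perp$ and $P_*$ is injective on $\h$. By \eqref{eq:lead}, the equation $(1-P)\mu=0$ is equivalent to a holomorphic equation $m'+o(1)=0$. By the Cauchy estimates and the implicit function theorem, in a smaller polydisc its solutions form a graph $m'=o(1)$ over the other coordinates. On this graph $P\mu=0$ is equivalent, by \eqref{eq:second}, to a holomorphic equation $m''+o(1)=0$, which we solve in the same way. Both equations are real.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Random gluings}\label{sec:random}

We now join solutions on consecutive segments by an element of the Torelli group, and then show that a random word offers many places at which to do so.

\subsection{Joining segments}

We call a set of homomorphisms $\psi:\pi_1(M\cup_wM')\to G$ {\em good} if each $\psi(\pi_1(\Sigma))$ is dense in $G$, each $H^1(\pi_1(M\cup_wM'),\g_{\Ad\psi})$ vanishes, and the characters $\tr\Ad\psi$ are pairwise distinct on $\pi_1(\Sigma)$.

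\begin{proposition}\label{prop:glue}
Let $v^\circ$ be an adapted basis of unit vectors. There is $\theta>0$ such that for every $K$ there are $u\in\mathcal{I}$ and $T_0$ with the following property. Suppose that $w=\varphi_1\cdots\varphi_n$ contains $k$ subwords, called markers, such that:
\begin{itemize}
\item{The product of each marker is the image of $u$ in $\Mod(\Sigma)$.}
\item{The markers are separated from each other and from the ends of the word by at least $T_0$ letters.}
\item{The subwords before any marker, between any two markers, and after any marker are $K$-regular initial, middle and final segments respectively, whose bases at inner ends are within $\theta$ of $v^\circ$.}
\end{itemize}
Then there is a good set of $2^k-1$ homomorphisms.
\end{proposition}
\begin{proof}
Take $\Psi,x_*,y_*$ from Proposition \ref{prop:model} for the basis $v^\circ$. In the local space of orbits near $x_*^+$, the images of $V^+$ and $\Psi^{-1}(V^-)$ are submanifolds of dimension $e=(g-1)d$ whose tangent spaces meet in zero. We can therefore choose real invariant holomorphic maps $\xi,\eta$ from a neighbourhood of $x_*^+$ to $\CC^e$ such that
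\begin{itemize}
\item{on $V^+$, $\eta=0$ and $\xi$ is a submersion;}
\item{on $\Psi^{-1}(V^-)$, $\xi=0$ and $\eta$ is a submersion.}
\end{itemize}
By counting dimensions, the tangent spaces of $V^+$ and $\Psi^{-1}(V^-)$ span $\ker d\mu_0$. So $(\xi,\eta,\mu_0)$ is a submersion with fibres of dimension $d$. For small $\epsilon$ the same holds on a fixed neighbourhood with $\mu_0$ replaced by $\mu_\epsilon(p)=\epsilon^{-2}\mu(\epsilon p)$. In $\mu_\epsilon^{-1}(0)$ these fibres are tangent to the orbits. Hence two real points of $\mu_\epsilon^{-1}(0)$ near $x_*^+$ with the same $(\xi,\eta)$ are conjugate by an element of $G$ near the identity.

Proposition \ref{prop:approx} gives, for small $\epsilon$, an element $u$ and a map $\Psi'$ within $\theta$ of $\Psi$, such that $\phi_{\epsilon\Psi'(p)}$ is conjugate to $\phi_{\epsilon p}\circ u$ by a fixed element of $G$. For a middle segment define maps on $Z'$ by
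\begin{equation*}
(\xi^-,\eta^-)=(\xi,\eta)\big(\Psi'^{-1}(p(0)/\epsilon)\big),\qquad(\xi^+,\eta^+)=(\xi,\eta)(p(T)/\epsilon).
\end{equation*}
By Propositions \ref{prop:bvp} and \ref{prop:relation}, these differ by $O(\theta)+o(1)$ from the maps $(0,\eta(\Psi^{-1}y^-))$ and $(\xi(x^+),0)$ on $Z$. Here the constant in $O(\theta)$ does not depend on $K$.

At $(x_*,y_*)$, a tangent vector to $Z$ killed by the differentials of $\eta(\Psi^{-1}y^-)$ and $\xi(x^+)$ has the form $([\zeta,x_*],[\zeta',y_*])$. Since $Z$ is invariant and the pair is matched, $\zeta=\zeta'$. As $\dim Z=2e+d$, these two maps together form a submersion. By the Cauchy estimates, $(\eta^-,\xi^+)$ is then a submersion on $Z'$ with fibres tangent to the orbits. It has a real holomorphic section over a polydisc of radius $2r$, where $r$ is small and independent of $K$. Composing with this section gives
\begin{equation*}
(\xi^-,\eta^+)=\Theta(\eta^-,\xi^+),\qquad\Theta=O(\theta)+o(1).
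\end{equation*}
In the same way an initial segment gives $\eta^+=\Theta(\xi^+)$ and a final one $\xi^-=\Theta(\eta^-)$. Choose first $\theta$, and then $\epsilon$ and $T_0$ depending on $K$, so that on the polydisc of radius $r$ every $\Theta$ is bounded by $r/2$ and is $\frac12$-Lipschitz for the maximum norm. This fixes $u$.\\

Now select a non-empty set of $j$ markers. They cut the word into segments numbered $0,\dots,j$, inside which the other markers are treated as ordinary letters. Consider the equations
\begin{equation}\label{eq:system}
\eta_1=\Theta_0(\xi_1),\qquad(\xi_l,\eta_{l+1})=\Theta_l(\eta_l,\xi_{l+1})\quad(0<l<j),\qquad\xi_j=\Theta_j(\eta_j).
\end{equation}
The right hand sides define a real contraction of a product of polydiscs, so there is a real solution. It gives a real sequence $p(t)$ with $\mu=0$ on each segment. At each selected marker the values of $(\xi,\eta)$ from the two sides agree, so after conjugating the segments in turn by elements of $G$ they fit together. We obtain $\phi:\pi_1(\Sigma)\to G$ which extends over $M$, and such that $\phi\circ w$ extends over $M'$. This defines $\psi$. We have used $u$ as the lift of each selected marker, but a change of lifts only alters the action on $\pi_1(\Sigma)$ by an inner automorphism.

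By \cite[Theorem 2.1]{BG03}, elements in a sufficiently small neighbourhood of the identity of $G$ generate a dense subgroup if their logarithms generate $\g$. Just before a selected marker $p(t)/\epsilon$ is close to $x_*^+$. Hence $\phi$ has dense image, provided $\epsilon$ was chosen small enough.

A cocycle of $\pi_1(M\cup_wM')$ with values in $\g$ gives a solution $\dot p(t)$ of the linearised problem on each segment, with $d\mu(\dot p)=0$. On a middle segment $(x,y)\mapsto p(T)$ is a local biholomorphism, since $p(T)$ determines the whole sequence holomorphically. Thus $\mu(x,y)$ is a submersion, and $\dot p$ is tangent to $Z'$. The variations of the $\xi_l,\eta_l$ therefore satisfy the linearisation of \eqref{eq:system}, and vanish by the contraction property. So $\dot p$ is tangent to the orbit at the first selected marker, and after subtracting a coboundary the cocycle vanishes on $\pi_1(\Sigma)$. By Proposition \ref{prop:filling} it vanishes on $\pi_1(M)$ and $\pi_1(M')$, which generate the whole group.

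Finally, since $\langle x_{*1},x_{*1}\rangle\neq0$, there is $a\in F$ with $\langle x_*^+(a),x_*^+(a)\rangle\neq0$. We have
\begin{equation*}
\tr\Ad\phi_p(a)-d=\tfrac12\langle p(a),p(a)\rangle+O(|p|^3).
\end{equation*}
If a marker begins just after time $t$, then $|\tr\Ad\phi(\varphi_1\cdots\varphi_t(a))-d|$ is at least $C^{-1}\epsilon^2$ when that marker is selected. It is at most $C\epsilon^2e^{-\lambda_1T_0}$ when it is not, by Proposition \ref{prop:bvp}. For large $T_0$ the character thus determines the selected set.
\end{proof}

\subsection{Counting markers}

\begin{theorem}\label{thm:main}
Let $G$ be a non-trivial connected semisimple Lie group and let $M,M'$ be fillings of $\Sigma$. There is $c>0$ such that almost surely, for all large $n$, there is a good set of at least $e^{cn}$ homomorphisms $\pi_1(N_n)\to G$.
\end{theorem}
\begin{proof}
Extend $(\varphi_t)$ to an independent sequence indexed by $\Z$. By the theorem of Oseledets \cite{Ose68}, there are almost surely lines $\R v_i(t)$, with $|v_i(t)|=1$, which are carried to one another by the $A_t$ and are characterised by
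\begin{equation*}
\lim_{t\to\pm\infty}t^{-1}\log|\ell_i(0,t)|=\lambda_i.
\end{equation*}
Since $\omega$ is preserved, these bases are adapted and $|\omega(v_i(t),v_{-i}(t))|^{-1}$ grows subexponentially. Thus almost surely there is $K_0\ge1$ such that for all $i,t$
\begin{equation}\label{eq:tempered}
\big|\log|\ell_i(0,t)|-\lambda_it\big|\le\log K_0+\delta|t|,\qquad|\omega(v_i(t),v_{-i}(t))|\ge K_0^{-1}e^{-\delta|t|}.
\end{equation}
Choose $v^\circ$ in the support of the law of the basis $v_i(0)$, taken up to signs, and let $\theta$ be given by Proposition \ref{prop:glue}. Let $\mathcal{E}$ be the event that \eqref{eq:tempered} holds and that $v_i(0)$ is within $\theta$ of $v^\circ$ up to signs. Fix $K_0$ so large that $\mathcal{E}$ has positive probability, and take $u,T_0$ for $K=K_0^2$.

Write the image of $u$ as a word $W$ of length $l$ in the support of $\nu$. Say that there is a marker at time $t$ if $\varphi_{t+1},\dots,\varphi_{t+l}$ spell $W$, and the sequence obtained by deleting these letters and moving the origin to $t$ lies in $\mathcal{E}$. By independence this event has positive probability. By the ergodic theorem there is $c'>0$ such that almost surely, for all large $n$, we can find at least $c'n$ markers inside $[n/4,3n/4]$ separated by at least $T_0$ letters.

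As $W$ acts trivially on $H$, deleting it does not change the Oseledets lines at the remaining times. So the bases at both ends of a marker can be taken within $\theta$ of $v^\circ$, and \eqref{eq:tempered} holds forwards from its end and backwards from its beginning. For times $s,t$ in a segment, apply \eqref{eq:tempered} at the inner end nearest to $s$. The distances of $s$ and $t$ from this end add up to at most $2\rho(s)+|t-s|$, which gives the two inequalities of Definition \ref{def:regular}.

It remains to check the conditions involving $U$ and $U'$. The primitive part of $\bigwedge^gH$ is a strongly irreducible proximal representation of $Sp(2g,\Z)$, and the line $\bigwedge^gH^+(n)$ is distributed according to the stationary measure on its projective space. Guivarc'h's regularity theorem \cite[Chapter 14]{BQ16} states that this measure gives mass $O(r^\alpha)$ to the $r$-neighbourhood of any hyperplane, for some $\alpha>0$. Hence the determinant of the projection $H^+(n)\to H/U'$ has absolute value less than $e^{-\delta n/4}$ with exponentially small probability. By the Borel--Cantelli lemma, almost surely the inverse has norm at most $e^{\delta n/4}$ for all large $n$. The same theorem for the inverse walk shows that $H^-(0)$ is almost surely transverse to $U$. Since the initial and final segments have length at least $n/4$, they are $K$-regular for large $n$. Proposition \ref{prop:glue} now gives a good set of at least $2^{c'n}-1$ homomorphisms.
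\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Consequences}\label{sec:cons}

\subsection{Intersections of branes}

Let $\sigma$ define a real form of the non-trivial group $G^c$, and let $G$ be the identity component of its fixed point set. Let $f,f'$ be orientation reversing involutions of $\Sigma$, of any topological types, and put $f_n=w_nf'w_n^{-1}$.

\begin{theorem}\label{thm:branes}
There is $c>0$ such that almost surely, for all large $n$, the branes $\mathcal{B}_f$ and $\mathcal{B}_{f_n}$ meet transversely in at least $e^{cn}$ smooth points of $\mathcal{M}_{G^c}(\Sigma)$ which are fixed by $i_1$ and have holonomy dense in $G$.
\end{theorem}
\begin{proof}
Apply Theorem \ref{thm:main} to $M_f$ and $M_{f'}$. The restrictions $\phi$ to $\pi_1(\Sigma)$ are Zariski dense in $G^c$ and have distinct characters, so they give distinct smooth points. They are fixed by $i_1$ and lie in $\mathcal{B}_f\cap\mathcal{B}_{f_n}$. The tangent space to $\mathcal{B}_f$ at $\phi$ is the $f$-invariant part of $H^1(\Sigma,\g^c_{\Ad\phi})$. As the local system is pulled back from $\Sigma/f$, this is the image of $H^1(M_f,\g^c_{\Ad\psi})$, and similarly on the other side. By the Mayer--Vietoris sequence the two tangent spaces meet in the image of $H^1(N_n,\g^c_{\Ad\psi})=0$. Both are half dimensional, so the intersection is transverse.
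\end{proof}

\begin{remark}
The situation is different when two involutions are anti-holomorphic for the same complex structure. Both branes are then preserved by real rescaling of the Higgs field, so an isolated intersection point is a variation of Hodge structure. By \cite{Sim92} its holonomy cannot be dense in a real form such as $SL(3,\R)$.
\end{remark}

\subsection{Finite quotients}

Let $\mathbf{G}$ be a simply connected simple Chevalley group, and let $Q_p$ be the quotient of $\mathbf{G}(\mathbb{F}_p)$ by its centre.

\begin{theorem}\label{thm:finite}
There is $c>0$ such that almost surely, for all large $n$, there is a set of primes $p$ of positive density for which $\pi_1(N_n)$ surjects onto a product of at least $e^{cn}$ copies of $Q_p$.
\end{theorem}
\begin{proof}
Apply Theorem \ref{thm:main} to the connected group $\mathbf{G}(\R)$. Since $H^1$ vanishes, the $\mathbf{G}(\CC)$-orbit of each $\psi$ is open in $\Hom(\pi_1(N_n),\mathbf{G}(\CC))$ \cite{Wei64}, and so contains an algebraic point. We may thus conjugate all the $\psi$ into $\mathbf{G}(E)$ for one number field $E$. The primes $p$ which split completely in $E$ have positive density. By strong approximation for Zariski dense subgroups \cite{Wsf84}, for all but finitely many of them each $\psi$ reduces, modulo a prime above $p$, to a surjection onto $\mathbf{G}(\mathbb{F}_p)$.

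For large $p$ the characters $\tr\Ad\psi$ remain distinct after reduction. The automorphisms of $Q_p$ are then induced by algebraic automorphisms \cite{Ste60}, which preserve $\tr\Ad$. So the maps to the non-abelian simple group $Q_p$ have distinct kernels, and their product is surjective.
\end{proof}

Our construction only finds connections which stay close to the trivial one along the whole of $N_n$, and the constant $c$ which it produces is small. We have not determined the true exponential growth rate, or how it depends on the real form.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{thebibliography}{BarSch16}

\bibitem[BarSch14]{BS14} D. Baraglia, L. P. Schaposnik, Higgs bundles and $(A,B,A)$-branes. {\em Comm. Math. Phys.} {\bf 331} (2014), 1271-1300.

\bibitem[BarSch16]{BS16} D. Baraglia, L. P. Schaposnik, Real structures on moduli spaces of Higgs bundles. {\em Adv. Theor. Math. Phys.} {\bf 20} (2016), 525-551.

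\bibitem[BQ16]{BQ16} Y. Benoist, J.-F. Quint, {\em Random walks on reductive groups}. Springer (2016).

\bibitem[BGe03]{BG03} E. Breuillard, T. Gelander, On dense free subgroups of Lie groups. {\em J. Algebra} {\bf 261} (2003), 448-467.

\bibitem[BGl25]{BGl25} E. Breuillard, I. Glazer, Word maps and random words, arXiv:2502.00417 (2025).

\bibitem[Can09]{Can09} S. Cantat, Bers and H\'enon, Painlev\'e and Schr\"odinger. {\em Duke Math. J.} {\bf 149} (2009), 411-460.

\bibitem[DT06]{DT06} N. M. Dunfield, W. P. Thurston, Finite covers of random $3$-manifolds. {\em Invent. Math.} {\bf 166} (2006), 457-521.

\bibitem[For17]{For17} F. Forstneri\v{c}, {\em Stein manifolds and holomorphic mappings}, second edition. Springer (2017).

\bibitem[FM13]{FM13} L. Funar, J. March\'e, The first Johnson subgroups act ergodically on $SU_2$-character varieties. {\em J. Differential Geom.} {\bf 95} (2013), 407-418.

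\bibitem[Gol86]{Gol86} W. M. Goldman, Invariant functions on Lie groups and Hamiltonian flows of surface group representations. {\em Invent. Math.} {\bf 85} (1986), 263-302.

\bibitem[GM89]{GM89} I. Ya. Goldsheid, G. A. Margulis, Lyapunov indices of a product of random matrices. {\em Russian Math. Surveys} {\bf 44} (1989), no. 5, 11-71.

\bibitem[Mah10]{Mah10} J. Maher, Random Heegaard splittings. {\em J. Topol.} {\bf 3} (2010), 997-1025.

\bibitem[Ose68]{Ose68} V. I. Oseledets, A multiplicative ergodic theorem. {\em Trans. Moscow Math. Soc.} {\bf 19} (1968), 197-231.

\bibitem[SW22]{SW22} W. Sawin, M. M. Wood, Finite quotients of $3$-manifold groups, arXiv:2203.01140 (2022).

\bibitem[Shi67]{Shi67} L. P. Shilnikov, On a Poincar\'e--Birkhoff problem. {\em Math. USSR-Sb.} {\bf 3} (1967), 353-371.

\bibitem[Sim92]{Sim92} C. T. Simpson, Higgs bundles and local systems. {\em Publ. Math. IH\'ES} {\bf 75} (1992), 5-95.

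\bibitem[Ste60]{Ste60} R. Steinberg, Automorphisms of finite linear groups. {\em Canad. J. Math.} {\bf 12} (1960), 606-615.

\bibitem[Wei64]{Wei64} A. Weil, Remarks on the cohomology of groups. {\em Ann. of Math.} {\bf 80} (1964), 149-157.

\bibitem[Wsf84]{Wsf84} B. Weisfeiler, Strong approximation for Zariski-dense subgroups of semi-simple algebraic groups. {\em Ann. of Math.} {\bf 120} (1984), 271-315.

\bibitem[Zen18]{Zen18} R. Zentner, Integer homology $3$-spheres admit irreducible representations in $SL(2,\CC)$. {\em Duke Math. J.} {\bf 167} (2018), 1643-1712.

\end{thebibliography}
\end{document}
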